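\documentclass[11pt,a4paper]{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Uc}{\mathcal U}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{Backward uniqueness at singular times for the harmonic map heat flow: finite-time extinction and Type~I rigidity}
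\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether a harmonic map heat flow between closed manifolds is determined by its limit at a singular time, and show that in general it is not. We construct a smooth metric on $S^8\times\mathbb T^2$ and a non-constant flow from the round two-sphere which bubbles at one point and becomes constant in finite time. In the opposite direction, we prove that a flow with conical Type~I singularities is determined by the values of its limit on any set of positive measure. The example is obtained by attaching a collapsing bubble to solutions of the linear heat equation that have a point source and vanish at the final time. The uniqueness theorem combines unique continuation on the final time slice with a Carleman estimate and logarithmic convexity. The same tools show that every blow-up solution of the Sobolev-subcritical semilinear heat equation is determined by any piece of positive measure of its final profile.
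\end{abstract}

\noindent\textbf{Key words and phrases.} Harmonic map heat flow; backward uniqueness; unique continuation; bubbling; Carleman estimates; semilinear heat equation.

\medskip
\noindent\textbf{MSC2020 subject classifications.} Primary 58E20, 35B60; Secondary 35B44, 35K58.

\section{Introduction}

The harmonic map heat flow of Eells and Sampson \cite{ES} is the gradient flow of the Dirichlet energy and a basic model for singularity formation in geometric analysis. It can blow up in finite time even on a surface \cite{CDY}. Struwe \cite{Struwe} continued it past each singular time by discarding the bubbles and restarting from the weak limit, known as the body map.

\subsection{Problem and setting}

Let $M$ and $N$ be closed Riemannian manifolds, with $M$ connected and $N$ isometrically embedded in $\R^L$ with second fundamental form $\II$. The flow is
\begin{equation}\label{eq:hmf}
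\partial_tu=\Delta u-\II_u(\nabla u,\nabla u),\qquad u\colon M\times[0,T)\to N.
\end{equation}
Two solutions that are smooth up to time $T$ and agree there are identical, by classical backward uniqueness \cite{LM,BT}. We study whether this remains true when $T$ is a singular time. The simplest instance is whether a non-constant flow can become constant in finite time.

On $\R^n$, if the gradients stay bounded outside a ball, uniqueness follows from the exterior theorem of Escauriaza, Seregin and \v Sver\'ak \cite{ESS}, whatever happens inside the ball. As stressed in \cite{DH}, no such theorem holds on a closed manifold, because there the heat equation can be steered to zero from any ball. The issue is therefore whether a singularity can play the role of such a control.

\subsection{Main results and proof strategy}

Theorem~\ref{thm:ext} shows that it can: for a suitable smooth target, a non-constant flow from the round $S^2$ has constant body map. Theorem~\ref{thm:rig} shows that a conical Type~I singularity cannot, and that in this case a set of positive measure in the final slice already determines the flow.

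Write $s=T-t$. In the example, a bubble of size $\lambda=se^{-1/s}$ concentrates at a point $p$. Outside the bubble the map takes values in a flat part of the target, where it solves the linear heat equation with a monopole and a quadrupole source at $p$. We make both sources oscillate so that this outer solution vanishes at $s=0$. Inside the bubble we prescribe the map and then choose the metric. Almost every error can be removed in this way. The exception is one scalar condition at each time, which comes from the scale invariance of the energy and ties the rate of collapse to the strength of the monopole. We choose the monopole to satisfy it.

For the uniqueness theorem, let $v$ be the difference of two flows. Unique continuation makes $v$ exponentially small at regular points. A Carleman estimate carries part of this decay to distance $\sqrt s$ from the singular set, and leads to $\|v\|_{L^2(M)}\le Ce^{-c/\sqrt s}$. On the other hand, the equation for $v$ is nearly symmetric, so a non-zero $v$ decays at most like a power of $s$.

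\subsection{Comparison with the existing literature}

Forward uniqueness after bubbling fails among weak solutions whose energy may increase \cite{BDH,Top1}. Topping \cite{Top2} showed that for a smooth target the body map can be discontinuous, and recent work gives conditions under which it is continuous \cite{HLS,RWW}. To our knowledge, it was not known whether the body map determines the flow on a closed domain, or even whether it can be constant.

The closest positive result is due to Daniels-Holgate and Hershkovits \cite{DH}. They conjecture backward uniqueness past singularities for mean curvature flow in $\R^3$, and prove it at isolated asymptotically conical singularities when the entire final slices agree. A result for the conjugate linearized equation at nondegenerate cylindrical singularities appears in \cite{DHS}. Theorem~\ref{thm:ext} shows that the harmonic map analogue of their conjecture is false. Theorem~\ref{thm:rig} is the analogue of their theorem, with agreement required only on a set of positive measure and with singular sets of positive dimension allowed. Its proof follows their scheme of passing from the regular region to the conical region and then to the core.

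Our Carleman weight combines the time weight of \cite{DH} with the Gaussian weight of \cite{EF}. The local unique continuation results are those of \cite{EFV}, in the vector-valued form explained in \cite{BS}. In the example, the use of a torus factor and of a path spiralling towards a circle of bubbles is an idea of Topping \cite{Top2}. Choosing the solution first and the coefficients afterwards is the method of Pli\'s \cite{Plis}. The outer solutions are explicit instances of the null controllability of the one-dimensional heat equation \cite{FR}.

\subsection{Organization of the paper}

Section~\ref{sec:frame} contains the precise statements. Section~\ref{sec:rig} develops the linear theory at a singular time, and Section~\ref{sec:bubble} builds the map used in the example. Both theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:app} applies the linear theory to the semilinear heat equation.

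\section{Framework, assumptions, and main theorems}\label{sec:frame}

We first define the final state and the class of singularities covered by the uniqueness theorem.

\subsection{The body map and the Type I assumption}

If $u$ is a smooth solution of \eqref{eq:hmf} and $T<\infty$, the energy identity gives $\partial_tu\in L^2(M\times[0,T))$. Hence $u(t)$ converges in $L^2$, and weakly in $H^1$, as $t\uparrow T$. The limit $u(T)$ is the \emph{body map}.

\begin{assumption}[Conical Type I bound]\label{ass:I}
There are a constant $\Lambda$ and a non-empty finite disjoint union $S\subset M$ of closed submanifolds of codimension at least two, for instance a finite set, such that
\[
|\nabla u(x,t)|\le\frac{\Lambda}{\dist(x,S)+\sqrt{T-t}}\qquad\text{on }M\times[0,T).
\]
\end{assumption}

This is the bound satisfied by a shrinking self-similar solution with a conical end.

\subsection{Main theorems and remarks}

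\begin{thm}[Finite-time extinction]\label{thm:ext}
There exist a smooth metric $g$ on $N=S^8\times\mathbb T^2$, a time $T\in(0,\infty)$, a point $p$ of the round sphere $S^2$, and a smooth harmonic map heat flow $u\colon S^2\times[0,T)\to(N,g)$ such that every $u(t)$ is non-constant, while $u(t)$ converges to a constant in $C^\infty_{\rm loc}(S^2\setminus\{p\})$ as $t\uparrow T$.
\end{thm}

In particular, Struwe's solution with initial value $u(0)$ agrees with a constant solution for all $t\ge T$. Pulling $u$ back to $S^2\times\mathbb T^{n-2}$ gives an example in every dimension $n\ge2$.

\begin{thm}[Type I rigidity]\label{thm:rig}
Let $u_1,u_2$ be smooth solutions of \eqref{eq:hmf} satisfying Assumption~\ref{ass:I} with the same set $S$. If $u_1(T)=u_2(T)$ on a set of positive measure, then $u_1\equiv u_2$.
\end{thm}

\begin{rem}
The flow in Theorem~\ref{thm:ext} satisfies $|\nabla u|\le C/\dist(\cdot,p)$, so the term $\sqrt{T-t}$ cannot be dropped from Assumption~\ref{ass:I}. Its target metric is not real analytic. We make no claim about bubbling into analytic targets, or about Type~I flows with irregular singular sets.
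\end{rem}

\section{PDE rigidity at a singular time}\label{sec:rig}

This section gives upper and lower bounds for solutions of linear inequalities whose coefficients blow up at the final time. We put $s=T-t$ and $\Pc=\partial_s+\Delta$. The domain $D$ is a closed connected $n$-manifold, a smooth bounded connected domain in $\R^n$, or $\R^n$. Functions take values in $\R^L$ and vanish on $\partial D$. We say that $v$ is \emph{exponentially small near $x_0$} if $|v|\le Ce^{-c/s}$ on a neighbourhood of $x_0$ for small $s$, with $c>0$.

\subsection{Unique continuation from sets of positive measure}

\begin{prop}[Local unique continuation]\label{prop:efv}
Suppose that $|\Pc v|\le\Lambda(|v|+|\nabla v|)$ on $Q=B_4\times[0,16]$, where the metric on $B_4\subset\R^n$ has ellipticity and Lipschitz constants at most $\Lambda$.
\begin{enumerate}
\item[(a)] If $v(\cdot,0)$ vanishes on a subset of $B_{1/2}$ of positive measure, then $v$ is exponentially small near the origin.
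\item[(b)] For $0<\varrho\le1/2$ there are $C$ and $\alpha\in(0,1)$, depending only on $n,L,\Lambda,\varrho$, such that
\[
\|v(\cdot,0)\|_{L^2(B_1)}\le C\|v(\cdot,0)\|_{L^2(B_\varrho)}^{\alpha}\|v\|_{L^2(Q)}^{1-\alpha}.
\]
\end{enumerate}
\end{prop}

Part (b) is \cite[Theorem~2(2)]{EFV}. Part (a) follows from \cite[Theorems~1 and~2(3)]{EFV}, since a Muckenhoupt weight is positive almost everywhere. These results are stated for scalar functions. They hold for systems because the underlying quadratic estimates can be summed over the components before the differential inequality is used; see the proof of \cite[Lemma~4.1]{BS}.

\subsection{Propagation of decay}

For $x_0\in D$ and $\tau>0$, set
\[
\rho=\tfrac18\dist(\cdot,x_0)^2,\qquad \varphi=\tau s^{-3/4}-\rho/s.
\]
A relatively open set $U\subset\overline D$ containing $x_0$ is \emph{admissible} if, on $U$, the function $\rho$ is smooth, $\Hess\rho\le5/16$, $\Delta^2\rho$ is bounded, and the outer normal derivative $\partial_\nu\rho$ is non-negative on $\partial D$. Since $\Hess\rho=1/4$ at $x_0$, small interior balls are admissible. So is $U=D=\R^n$.

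\begin{lem}[Carleman estimate]\label{lem:carl}
If $U$ is admissible, $\tau$ is large, and $v$ has compact support in $U\times(0,1)$, then
\[
\iint e^{2\varphi}\Bigl(\frac{\tau}{8}s^{-5/4}|v|^2+\frac18s^{1/2}|\nabla v|^2\Bigr)\le\iint e^{2\varphi}s^{3/2}|\Pc v|^2.
\]
\end{lem}

\begin{proof}
Let $w=e^\varphi v$. Since $|\nabla\rho|^2=\rho/2$, we have $e^\varphi\Pc v=\mathcal Sw+\mathcal Aw$, where
\[
\mathcal S=\Delta+\Phi,\qquad \mathcal A=\partial_s-2\nabla\varphi\cdot\nabla-\Delta\varphi,\qquad
\Phi=|\nabla\varphi|^2-\varphi_s=\tfrac34\tau s^{-7/4}-\frac{\rho}{2s^2}.
\]
Integration by parts shows that $2\iint s^{3/2}\mathcal Sw\cdot\mathcal Aw$ equals
\[
\iint s^{3/2}\Bigl[\frac{3}{2s}|\nabla w|^2+4\Hess\varphi(\nabla w,\nabla w)
+\Bigl(2\nabla\varphi\cdot\nabla\Phi-\Phi_s-\frac{3\Phi}{2s}-\Delta^2\varphi\Bigr)|w|^2\Bigr]
\]
plus the non-negative boundary term $2\int\!\int_{\partial D}s^{1/2}\partial_\nu\rho\,|\partial_\nu w|^2$. The first two terms in the bracket add up to at least $|\nabla w|^2/(4s)$. The coefficient of $|w|^2$ is
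\[
\frac{3}{16}\tau s^{-11/4}+\frac{|\nabla\varphi|^2}{2s}+\frac{\Delta^2\rho}{s}.
\]
We conclude by using $e^{2\varphi}|\nabla v|^2\le2|\nabla w|^2+2|\nabla\varphi|^2|w|^2$.
\end{proof}

\begin{lem}[Propagation of decay]\label{lem:prop}
Let $U$ be admissible, and let $v(\cdot,s)$ be supported in a fixed compact subset of $U$ for $0<s\le s_0\le1$. Suppose that $|v|+|\nabla v|+|v_s|\le\Lambda s^{-\Lambda}$ and
\[
|\Pc v|\le\frac{|\nabla v|}{5\sqrt s}+\frac{\Lambda|v|}{s}+E,\qquad
\|e^{-\rho/s}E(\cdot,s)\|_{L^2}\le\Lambda e^{-\gamma(s)},
\]
where $\gamma(s)=a/s-b/\sqrt s$ with $a>0$ and $b\ge0$. If $v$ is exponentially small near $x_0$, then for small $s$,
\begin{equation}\label{eq:prop}
|v(x,s)|^{n+3}\le Cs^{-C}\exp\bigl(2\rho(x)/s-2\gamma(s)\bigr).
\end{equation}
Neither $C$ nor the range of $s$ depends on the constants in the hypothesis of exponential smallness.
\end{lem}

\begin{proof}
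\emph{Step 1: A weighted bound.}
Fix $s_1\in(0,s_0)$. Apply Lemma~\ref{lem:carl} to $v$ times a cutoff in $s$ that equals one on $[2\varepsilon,s_1]$ and is supported in $(\varepsilon,s_0)$. Since $3/25<1/8$, the terms $|\nabla v|/(5\sqrt s)$ and $\Lambda|v|/s$ are absorbed for large $\tau$. As $s\to0$, the function $e^\varphi v$ decays faster than any power of $s$: near $x_0$ by hypothesis, and elsewhere because $\rho$ is bounded below. Letting $\varepsilon\to0$, we obtain
\begin{equation}\label{eq:weighted}
\int_0^{s_1}\!\!\int e^{2\varphi}|v|^2\le C\iint e^{2\varphi}E^2+C\exp\bigl(2\tau s_1^{-3/4}\bigr).
\end{equation}

\smallskip\noindent\emph{Step 2: Choice of $\tau$.}
For small $\sigma$, take $\tau=\frac43a\sigma^{-1/4}-\frac23b\sigma^{1/4}$. The function $\tau s^{-3/4}-\gamma(s)$ increases for $s<\sigma$ and decreases for $s>\sigma$. Its maximum is asymptotic to $a/(3\sigma)$, which is much larger than $\tau$. On $[\sigma,\sigma+\sigma^2]$, the oscillation of $\tau s^{-3/4}$ is bounded. Hence \eqref{eq:weighted} gives
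\[
\int_\sigma^{\sigma+\sigma^2}\!\!\int e^{-2\rho/s}|v|^2\le Ce^{-2\gamma(\sigma)}.
\]
By the polynomial bounds, $|v|\ge\frac12|v(x,\sigma)|$ within space-time distance $\sigma^C|v(x,\sigma)|\le\sigma^2$ of $(x,\sigma)$, for a suitable $C$. The oscillation of $\rho/s$ on this set is bounded, and \eqref{eq:prop} follows.
\end{proof}

\subsection{Backward uniqueness}

The lower bound uses the logarithmic convexity method of \cite{AN,BT}. Skew-symmetry allows a first-order term of critical size with no smallness condition.

\begin{lem}[Conditional backward uniqueness]\label{lem:bu}
Let $\overline D$ be compact. Suppose that $|\partial_tv-\Delta v-B^i\nabla_iv|\le C|v|/s$ on $D\times[t_0,T)$, where the matrices $B^i$ are skew-symmetric and
\[
s^{1/2}|B|+s|\nabla B|+s^{3/2}|\partial_tB|\le C.
\]
If $\|v(t)\|_{L^2}=O(s^k)$ for every $k$, then $v\equiv0$.
\end{lem}

\begin{proof}
The operator $\mathcal L=\Delta+B^i\nabla_i+\frac12\operatorname{div}B$ is symmetric, and $\partial_tv=\mathcal Lv+f$ with $|f|\le C|v|/s$. On an interval where $v(t)\ne0$, put $\mathcal F=-\langle\mathcal Lv,v\rangle/\|v\|^2$. Then $\|\nabla v\|^2\le(2\mathcal F+C/s)\|v\|^2$, and
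\[
\|v\|^2\frac{d\mathcal F}{dt}=-2\|(\mathcal L+\mathcal F)v\|^2-2\langle(\mathcal L+\mathcal F)v,f\rangle-\langle\partial_tB^i\nabla_iv,v\rangle
\le\frac{\|\nabla v\|^2}{4s}+\frac{C\|v\|^2}{s^2}.
\]
Thus $\frac d{dt}(s^{1/2}\mathcal F)\le Cs^{-3/2}$. It follows that $\mathcal F\le C/s$ and $\frac d{dt}\log\|v\|\ge-C/s$. If $v$ were non-zero at some time, we would have $\|v(t)\|\ge cs^C$ from then on, contrary to the hypothesis.
\end{proof}

\section{A bubble with a vanishing tail}\label{sec:bubble}

We now construct the map of Theorem~\ref{thm:ext}, as a function of $s=T-t$ for small $s>0$. It will solve the flow approximately for a background metric $g_0$, which is corrected in Section~\ref{sec:proofs}.

We use cylindrical coordinates $(x,\theta)\in\R\times\R/2\pi\mathbb Z$ on $S^2$, with $p$ at $x=-\infty$. Setting $r=e^x$, the round metric is $\omega(dx^2+d\theta^2)$ with $\omega=r^2(1+r^2/4)^{-2}$. If $\mathcal T_g(u)$ is the tension field for the flat cylinder and the target metric $g$, the flow reads
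\[
\Rc_g(u):=\mathcal T_g(u)+\omega u_s=0.
\]
Put
\[
\lambda=se^{-1/s},\qquad y=x-\log\lambda,\qquad \bn(\theta)=(\cos2\theta,\sin2\theta),
\]
and define the unit vector $\be(s)=e^{-200i/s}(\cos s,\sin s)\in\C^2=\R^4$.

Derivatives in $s$ are taken at fixed $x$. We write $f=O_*(h)$ if every derivative of $f$, including $f$ itself, is $O(s^{-K}h)$ for some $K$ depending on the derivative. We call $f$ \emph{negligible}, and write $f\in\Nc$, if $f=O_*(s^k)$ for all $k$. In formulas, $\Nc$ stands for a negligible term. Since $\lambda_s/\lambda=s^{-2}+s^{-1}$, these notions are unchanged if $y$ replaces $x$ as a coordinate. On the strip $|y|\le3$, both $r$ and $\omega$ are negligible.

\subsection{The outer and inner solutions}

\begin{lem}[Outer solutions]\label{lem:outer}
Let $b\in\{1,2\}$, $c=b(1+100i)$, and $P\in C^\infty([0,1];\C)$. There are complex-valued functions $w(x,s)$, $W(x,s)$ and $F(s)=e^{-c/s}(P+\Nc)$ with the following properties.
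\begin{enumerate}
\item[(a)] Both $w$ and $W\bn$ are smooth solutions of $\Pc v=0$ on $(S^2\setminus\{p\})\times(0,1)$, and they tend to zero in $C^\infty_{\rm loc}(S^2\setminus\{p\})$ as $s\to0$.
\item[(b)] For $r\le1$,
\[
w=Fx+O_*(e^{-b/s}),\quad w_x=F+O_*(re^{-b/s}),\quad W=\frac F{r^2}+\frac{F_s}4+O_*(re^{-b/s}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: A solution on an interval.}
For $k\in[0,1]$, let $z_k$ be the square root of $-4(c+k)$ with positive real part. Then $\operatorname{Re}z_k>2\pi$. Given $a\in C_c^\infty([0,1);\C)$, the function
\[
\Theta(\xi,s)=\int_0^1(ks)^{-1/2}\exp\Bigl(\frac{(z_k-\pi+\xi)^2}{4s}\Bigr)a(k)\,dk
\]
solves $\Theta_s+\Theta_{\xi\xi}=0$. For $|\xi|\le\pi$,
\[
\operatorname{Re}\,(z_k-\pi+\xi)^2\le-4b-2\pi(\pi-\xi).
\]
Hence $\Theta=O_*(e^{-b/s})$ there, and $\Theta(-\pi,\cdot)\in e^{-c/s}\Nc$. Moreover,
\[
e^{c/s}\Theta(\pi,s)=\int_0^\infty e^{-\ell}\ell^{-1/2}a(s\ell)\,d\ell
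\]
is smooth up to $s=0$, where its $j$-th derivative is $\Gamma(j+\frac12)a^{(j)}(0)$. By Borel's lemma we can choose $a$ so that
\[
F:=-e^{-s/4}\bigl(\Theta(\pi,s)+\Theta(-\pi,s)\bigr)=e^{-c/s}(P+\Nc).
\]

\smallskip\noindent\emph{Step 2: Transfer to the sphere.}
Let $\psi\in[0,\pi)$ be the distance from the antipode of $p$, so that $r=2\cot(\psi/2)$ and $\omega=\sin^2\psi$. For $f\in C^\infty([-\pi,\pi])$, set
\[
\mathcal Mf(\psi)=\int_{-\psi}^{\psi}\frac{f(\xi)\,d\xi}{\sqrt{2\cos\xi-2\cos\psi}}
=\int_{-\pi/2}^{\pi/2}\frac{f(\xi)}{\cos(\xi/2)}\,d\alpha,
\qquad \sin\frac\xi2=\sin\frac\psi2\sin\alpha.
\]
The second expression is smooth and even in $\psi$, so $\mathcal Mf$ is smooth on $S^2\setminus\{p\}$. The operator $\mathcal M$ annihilates odd functions. By the Mehler--Dirichlet formula, it maps $\cos((l+\frac12)\xi)$ to $\pi$ times the $l$-th Legendre polynomial of $\cos\psi$. Cutting off $f$ near $\pm\pi$ and expanding in a Fourier series therefore gives
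\[
\Delta\mathcal Mf=\mathcal M(f''+f/4).
\]
Consequently $w=e^{-s/4}\mathcal M\Theta$ solves $\Pc w=0$. Set
\[
W=-\tfrac12\sin^2\psi\,\frac{\partial^2w}{\partial(\cos\psi)^2}=-\tfrac12\partial_x(\omega^{-1}w_x).
\]
Differentiating the equation for $w$ twice in $\cos\psi$, as in the definition of the associated Legendre functions, gives $\Pc(W\bn)=0$. Since $\sin^2\psi\,\bn$ is smooth on $S^2$ and $\Theta=O_*(e^{-b/s})$, this proves (a).

\smallskip\noindent\emph{Step 3: Expansion at $p$.}
For $x\le0$, the complete elliptic integral $\int_0^{\pi/2}d\alpha/\cos(\xi/2)$ equals $-x+O(1)$. As $\pi-|\xi|\le\pi\cos(\xi/2)$, it follows that
\[
\mathcal Mf=-\bigl(f(\pi)+f(-\pi)\bigr)x+O(\|f\|_{C^1}).
\]
Thus every $s$-derivative of $w-Fx$ is $O(s^{-K}e^{-b/s})$ for some $K$. Integrating $w_{xx}=-\omega w_s$ twice from $x=-\infty$ yields $w=Fx+G(s)+O_*(re^{-b/s})$ with $G=O_*(e^{-b/s})$. Higher $x$-derivatives are controlled by the equation. Substituting this expansion and integrating once more, we get
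\[
w_x=F-\tfrac12r^2\bigl(F_sx+G_s-\tfrac12F_s\bigr)+O_*(r^3e^{-b/s}).
\]
Since $\omega^{-1}=r^{-2}+\frac12+\frac1{16}r^2$, the expansion of $W$ follows.
\end{proof}

\begin{lem}[Inner solution]\label{lem:inner}
Let $\mu=\lambda^{-2}\be$. There is an $\R^4$-valued function $V(x,s)$ such that $\bn\otimes V$ is a smooth solution of $\Pc v=0$ on $\{r\le s\}$, including at $p$, and
\[
V=\mu r^2-\tfrac1{12}\mu_sr^4+O_*(\lambda^{-2}r^6).
\]
\end{lem}

\begin{proof}
Put $v_0=r^2$ and $v_j(x)=\frac12\int_{-\infty}^x\sinh(2x-2x')(\omega v_{j-1})(x')\,dx'$. Then $v_j''-4v_j=\omega v_{j-1}$ and $v_1=r^4/12+O(r^6)$. Since $\omega\le r^2$, induction gives $0\le v_j\le4^{-j}r^{2j+2}/(j!)^2$. Cauchy's estimate on a disc of radius $s^2/2$ gives $|\partial_s^j\mu|\le C\lambda^{-2}j!\,(2/s^2)^j$.

The series $V=\sum_{j\ge0}v_j(-\partial_s)^j\mu$ therefore converges with all derivatives, solves $V_{xx}-4V+\omega V_s=0$, and has the stated expansion. As $\bn\otimes V$ is bounded near $p$, the singularity there is removable.
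\end{proof}

\subsection{The map and the balancing condition}

Write $S^8=(\R^2\otimes\R^4)\cup\{\infty\}$ with coordinate $q$, and $\mathbb T^2=\C/(\mathbb Z+i\mathbb Z)$ with coordinate $Y$. Fix a smooth positive function $h$ with $h(\ell)=1$ for $\ell\le1/2$ and $h(\ell)=\ell^{-2}$ for $\ell\ge2$, and let
\[
g_0=h(|q|)^2|dq|^2+|dY|^2.
\]
This metric is Euclidean in the coordinates $(q,Y)$ for $|q|\le1/2$, and in the coordinates $(q/|q|^2,Y)$ for $|q|\ge2$. Define
\[
H(y)=4e^{-2y}h(e^{-2y})^2,\qquad I=\int_\R H(y)\,dy.
\]
We have $H=4e^{-2y}$ for $y\ge1$ and $H=4e^{6y}$ for $y\le-1$, so that
\begin{equation}\label{eq:I}
\int_{-1}^1H\,dy=I-2e^{-2}-\tfrac23e^{-6}.
\end{equation}

Apply Lemma~\ref{lem:outer} with $b=2$ to $P=s^2\cos s$ and to $P=s^2\sin s$. From now on, $W$ denotes the resulting $\C^2$-valued function. For $r\le1$,
\[
W=mr^{-2}+\tfrac14m_s+O_*(\lambda^2r),\qquad m=\lambda^2(\be+\Nc).
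\]
Let $w$ and $F$ be given by the same lemma with $b=1$ and $P=\sqrt{2I(1+s)}$. Since $\lambda\lambda_s=(1+s)e^{-2/s}$,
\begin{equation}\label{eq:flux}
\tfrac12|F|^2=I\lambda\lambda_s+\lambda^2\Nc.
\end{equation}
Choose a smooth function $\chi(y)$ equal to $0$ for $y\le-1$ and to $1$ for $y\ge1$, and define
\begin{equation}\label{eq:u}
u=\Bigl(\bn\otimes\Bigl(\chi W+(1-\chi)\frac V{|V|^2}\Bigr),\ \chi w\Bigr),\qquad u(p,s)=(\infty,0).
\end{equation}

As $s\to0$, we have $|W|=e^{-2y}+o(1)$ uniformly for $y\ge-3$, and $|V|=e^{2y}(1+o(1))$ uniformly for $y\le3$. So for small $s$, the map $u$ is smooth and sends $\{|y|\ge1\}$ into the two flat charts. There it solves the linear heat equation, and hence $\Rc_{g_0}(u)=0$. On $|y|\le3$,
\begin{equation}\label{eq:model}
u=u_0+\Nc,\qquad u_0=(e^{-2y}\bn\otimes\be,\,0).
\end{equation}
Each $u_0(\cdot,s)$ is a conformal map into the totally geodesic plane $\R^2\otimes\be(s)$, and is therefore harmonic. Also $\omega\,\partial_su_0\in\Nc$. We conclude that \emph{$\Rc_{g_0}(u)$ is negligible and supported in $|y|\le1$.}

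The components of $\Rc_g(u)$ along the derivatives of $u$ depend only on the space-time pullback $u^*g$. Suppose that $u^*g$ is independent of $\theta$ and that $u_\theta$ is orthogonal to $u_x$ and $u_s$. This holds for $g_0$. Set
\[
Q=\tfrac12(|u_x|^2-|u_\theta|^2),\qquad \Ec=\tfrac12(|u_x|^2+|u_\theta|^2),\qquad J=\langle u_x,u_s\rangle.
\]
Since the Levi-Civita connection is metric and torsion-free,
\begin{equation}\label{eq:tang}
\begin{aligned}
\langle\Rc_g(u),u_x\rangle&=Q_x+\omega J,\\
\langle\Rc_g(u),u_s\rangle&=J_x-\Ec_s+\omega|u_s|^2,\\
\langle\Rc_g(u),u_\theta\rangle&=0.
\end{aligned}
\end{equation}
Let $R_1$ and $R_2$ be the first two of these quantities for $g=g_0$. The next lemma is the reason for including the monopole $w$.

\begin{lem}[Balancing condition]\label{lem:bal}
We have $\int R_1\,dx\in\lambda^2\Nc$.
\end{lem}

\begin{proof}
At $y=1$, where $r=e\lambda$,
\[
Q=\tfrac12(W_x-2W)\cdot(W_x+2W)+\tfrac12|w_x|^2=-r^{-2}m\cdot m_s+\tfrac12|F|^2+O_*(\lambda^3).
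\]
Since $m\cdot m_s=2\lambda^3\lambda_s+\lambda^4\Nc$, identity \eqref{eq:flux} gives $Q=(I-2e^{-2})\lambda\lambda_s+\lambda^2\Nc$. At $y=-1$, Lemma~\ref{lem:inner} gives
\[
Q=\tfrac12(V_x-2V)\cdot(V_x+2V)=-\tfrac13r^6\mu\cdot\mu_s+O_*(\lambda^4)=\tfrac23e^{-6}\lambda\lambda_s+\lambda^2\Nc.
\]
For $|y|\le1$, it follows from \eqref{eq:model} and $\be\cdot\be_s=0$ that $\omega J=-\lambda\lambda_sH(y)+\lambda^2\Nc$. Now integrate $R_1=Q_x+\omega J$ over $|y|\le1$. The multiples of $\lambda\lambda_s$ cancel by \eqref{eq:I}.
\end{proof}

\begin{lem}[Tangential correction]\label{lem:corr}
There are negligible functions $\hat Q,\hat\Ec,\hat J$ of $(x,s)$, supported in $|y|\le1$, such that
\[
\hat Q_x+\omega\hat J=-R_1,\qquad \hat J_x-\hat\Ec_s=-R_2.
\]
\end{lem}

\begin{proof}
Fix $0\le\beta\in C_c^\infty(-1,1)$ with integral one. The functions
\[
\Ec_1=\beta(y)\int_0^s\!\!\int_\R R_2\,dx\,ds',\qquad J_1=\int_{-\infty}^x(\partial_s\Ec_1-R_2)\,dx'
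\]
are negligible and solve the second equation. They are supported in $|y|\le1$, because the integrand defining $J_1$ has total integral zero. By Lemma~\ref{lem:bal},
\[
Z(s):=\int_\R(R_1+\omega J_1)\,dx\in\lambda^2\Nc.
\]
As $\lambda$ is increasing, we also have $\int_0^sZ\,ds'\in\lambda^2\Nc$. Moreover $\int\omega\beta(y)\,dx=\lambda^2(c_0+\Nc)$ with $c_0>0$. Therefore
\[
\Psi=-\beta(y)\Bigl(\int_\R\omega\beta(y)\,dx\Bigr)^{-1}\int_0^sZ\,ds'
\]
is negligible. The pair $\hat\Ec=\Ec_1+\Psi_x$, $\hat J=J_1+\Psi_s$ still solves the second equation. Since $\omega$ does not depend on $s$, we have $\int\omega\Psi_s\,dx=-Z$, and so $\int(R_1+\omega\hat J)\,dx=0$. We may thus take $\hat Q=-\int_{-\infty}^x(R_1+\omega\hat J)\,dx'$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

For the first theorem we keep the map \eqref{eq:u} and modify $g_0$ near its image. For the second we play Lemma~\ref{lem:prop} against Lemma~\ref{lem:bu}.

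\begin{proof}[Proof of Theorem~\ref{thm:ext}]
\emph{Step 1: A left inverse for $u$.}
Write $q=(q',q'')$ according to the splitting $\R^4=\C\oplus\C$, and let $q\be\in\R^2$ denote contraction in the factor $\R^4$. Put
\[
\sigma(q)=\tfrac12\arcsin\bigl(2q'\cdot q''/|q|^2\bigr).
\]
On the open set where $0<\sigma<1/2$ and $|q\be(\sigma)|>|q|/2$, define $\Pi_0(q,Y)=(y,\theta,s)$, with $\theta\in\R/\pi\mathbb Z$, by
\[
e^{-2y}=|q|,\qquad \bn(\theta)=\frac{q\be(\sigma)}{|q\be(\sigma)|},\qquad s=\sigma.
\]
Then $\Pi_0\circ u_0$ is the identity. For $e^{-7}\le|q|\le e^7$, each derivative of $\Pi_0$ is bounded by a power of $1/\sigma$. The map $u$ is $\pi$-periodic in $\theta$, and \eqref{eq:model} gives $\Pi_0\circ u=\mathrm{id}+\Nc$ on
\[
\Sigma=(-3,3)\times\R/\pi\mathbb Z\times(0,2s_1).
\]
For small $s_1$, the contraction principle shows that $\Pi_0\circ u$ is a diffeomorphism onto a set containing $\Sigma'=\{|y|<2,\ 0<s<s_1\}$, and that its inverse on $\Sigma'$ is $\mathrm{id}+\Nc$. Let
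\[
\Uc=\Pi_0^{-1}(\Sigma')\cap\{|Y|<1/4\},\qquad \Pi=(\Pi_0\circ u)^{-1}\circ\Pi_0\colon\Uc\to\Sigma.
\]

Let $\eta\colon\Uc\to[0,1]$ be a product of three cutoffs in the variables $\sigma/s_1$, $|q\be(\sigma)|/|q|$ and $|Y|$. We require $\eta=1$ when these variables lie in $(0,\frac12]$, $[\frac34,1]$ and $[0,\frac18]$ respectively. We require $\eta=0$ when any of them is near its boundary value $1$, $\frac12$ or $\frac14$ respectively. All derivatives of $\eta$ and $\Pi$ are bounded by powers of $1/\sigma$.

Set $T=s_1/4$, and restrict $u$ to $0<s\le T$. Since $e^{-4}<|q|<e^4$ on $\Uc$, a point mapped by $u$ into $\Uc$ must have $|y|<3$. At every such point $\Pi\circ u=\mathrm{id}$, and $\eta=1$ near its image. All points with $|y|\le3/2$ are mapped into $\Uc$.

\smallskip\noindent\emph{Step 2: The tangential equations.}
With the functions of Lemma~\ref{lem:corr}, define
\[
\kappa=(\hat\Ec+\hat Q)\,dx^2+(\hat\Ec-\hat Q)\,d\theta^2+2\hat J\,dx\,ds,\qquad g_1=g_0+\eta\,\Pi^*\kappa.
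\]
The tensor $\eta\,\Pi^*\kappa$ vanishes near every point of $\partial\Uc$ with $\sigma>0$. All its derivatives tend to zero as $\sigma\to0$, because $\kappa$ is negligible. Its extension by zero is therefore smooth on $N$, and $g_1$ is a Riemannian metric if $s_1$ is small.

By Step~1, $u^*g_1=u^*g_0+\kappa$. Hence \eqref{eq:tang} applies to $g_1$, and Lemma~\ref{lem:corr} shows that $\Rc_{g_1}(u)$ is $g_1$-orthogonal to $u_x$, $u_\theta$ and $u_s$. It is still negligible and supported in $|y|\le1$.

\smallskip\noindent\emph{Step 3: The normal equations.}
Let $\Ec$ now denote the energy density for $g_1$, which is bounded away from zero on $\Sigma$. The covector field $\alpha=\Ec^{-1}g_1(\Rc_{g_1}(u),\cdot)$ along $u|_\Sigma$ is negligible, supported in $|y|\le1$, and annihilates the image of $du$ for $s\le T$. Cut it off smoothly for $s$ between $T$ and $\frac32T$, a range in which Steps 1 and~2 remain valid. Using the linear coordinates $\xi=(q,Y)$, put
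\[
f(\xi)=\eta(\xi)\,\alpha_{\Pi(\xi)}\bigl(\xi-u(\Pi(\xi))\bigr),\qquad\xi\in\Uc.
\]
As in Step~2, $f$ extends by zero to a smooth function on $N$. Along $u$ we have $f=0$ and $df=\alpha\circ(\mathrm{id}-du\,d\Pi)=\alpha$. For $g=e^fg_1$, the formula for the connection of a conformal metric gives
\[
\mathcal T_g(u)=\mathcal T_{g_1}(u)+df(u_x)u_x+df(u_\theta)u_\theta-\Ec\,\nabla^{g_1}f=\mathcal T_{g_1}(u)-\Rc_{g_1}(u).
\]
Thus $\Rc_g(u)=0$, and $t\mapsto u(\cdot,T-t)$ is a harmonic map heat flow into $(N,g)$. It is non-constant by \eqref{eq:model}. Since $\lambda\to0$, Lemma~\ref{lem:outer}(a) shows that it converges to $(0,0)$ in $C^\infty_{\rm loc}(S^2\setminus\{p\})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rig}]
Let $v=u_1-u_2$ and $\delta=\dist(\cdot,S)$. By interior parabolic estimates, $|\nabla^ju_i|\le C_js^{-j/2}$, and $u_i$ extends smoothly to $(M\setminus S)\times\{T\}$. Subtracting the equations gives
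\begin{equation}\label{eq:diff}
|\Pc v|\le\frac{C_0|\nabla v|}{\delta+\sqrt s}+\frac{C_0|v|}{(\delta+\sqrt s)^2}.
\end{equation}

\smallskip\noindent\emph{Step 1: The regular region.}
The set of points of $M\setminus S$ near which $v$ is exponentially small is open. By Proposition~\ref{prop:efv}(a), it is non-empty and relatively closed. Since $M\setminus S$ is connected, this set is all of $M\setminus S$.

\smallskip\noindent\emph{Step 2: The conical region.}
Fix $r$ so small that every ball of radius $3r$ is admissible for its centre and $\{\delta<2r\}$ is a tubular neighbourhood of $S$. Let $A=5C_0$, and take $x_0$ with $\delta(x_0)=r$. Multiply $v$ by a cutoff that equals one on $B_{2r}(x_0)$ and is supported in $B_{3r}(x_0)$. Multiply it also by a smooth function of $\delta/(A\sqrt s)$ that vanishes on $[0,1]$ and equals one on $[2,\infty)$.

By \eqref{eq:diff}, the product satisfies the differential inequality of Lemma~\ref{lem:prop} for small $s$. The error obeys $E\le C/s$ and is supported where $\dist(\cdot,x_0)\ge r-2A\sqrt s$. The lemma therefore applies with
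\[
\gamma(s)=\frac{r^2}{8s}-\frac{rA}{\sqrt s},
\]
uniformly in $x_0$. Given $x$ with $16A\sqrt s\le\delta(x)\le r$, choose $x_0$ on the normal geodesic from $S$ through $x$. Then $\rho(x)=(r-\delta(x))^2/8\le r^2/8-2rA\sqrt s$. By \eqref{eq:prop} and Step~1,
\begin{equation}\label{eq:cone}
|v|\le Ce^{-c/\sqrt s}\qquad\text{on }\{\delta\ge16A\sqrt s\}.
\end{equation}

\smallskip\noindent\emph{Step 3: The core.}
The set $\{\delta\le16A\sqrt s\}$ can be covered by $O(s^{-n/2})$ balls of radius $18A\sqrt s$ centred on $\{\delta=17A\sqrt s\}$. Rescale each of them parabolically to the unit ball, with $s$ as the origin of time. The coefficients in \eqref{eq:diff} become bounded independently of $s$. Since $v$ is bounded, Proposition~\ref{prop:efv}(b) with $\varrho=1/18$ and \eqref{eq:cone} give
\[
\|v(\cdot,s)\|_{L^2(M)}\le Ce^{-c/\sqrt s},
\]
with a smaller $c>0$.

\smallskip\noindent\emph{Step 4: Skew-symmetry and conclusion.}
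We antisymmetrize the equation as in \cite{Riv}. Let $P_z^\perp$ be the projection onto the normal space of $N$ at $z$, and extend $\II_z$ to $\R^L\times\R^L$ by projecting its arguments onto the tangent space. Put $G^i=-\II_{u_1}(\nabla^iu_1+\nabla^iu_2,\cdot)$. By the symmetry of $\II$,
\[
|\partial_tv-\Delta v-G^i\nabla_iv|\le C|v|/s.
\]
Since $G^i$ takes normal values, $(G^i)^{\mathsf T}=(G^i)^{\mathsf T}P_{u_1}^\perp$. Moreover,
\[
P_{u_1}^\perp\nabla v=(P_{u_2}^\perp-P_{u_1}^\perp)\nabla u_2=O(|v|/\sqrt s).
\]
We may thus replace $G^i$ by $B^i=G^i-(G^i)^{\mathsf T}$. The derivative estimates for $u_1$ and $u_2$ give the bounds on $B$ required in Lemma~\ref{lem:bu}. That lemma and Step~3 yield $v\equiv0$.
\end{proof}

\section{Application to semilinear heat equations}\label{sec:app}

When the difference of two solutions satisfies an inequality without a gradient term, Lemma~\ref{lem:prop} applies across the singular set, and no assumption on the shape of that set is needed. Let $D$ be $\R^n$ or a smooth bounded connected domain, let $p>1$, and consider
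\begin{equation}\label{eq:fuj}
\partial_tu=\Delta u+|u|^{p-1}u\ \text{ in }D\times(0,T),\qquad u=0\ \text{ on }\partial D,\qquad u(0)\in L^\infty(D).
\end{equation}
Solutions are classical for $t>0$ and bounded on $D\times[0,T']$ for each $T'<T$. A point of $D$ is \emph{regular} if $u$ is bounded near it up to time $T$. The \emph{final profile} $u(T)=\lim_{t\uparrow T}u(t)$ exists on the regular set. The solution is of \emph{Type~I} if $\|u(t)\|_\infty\le Cs^{-1/(p-1)}$. When $(n-2)p<n+2$, every solution is of Type~I. This is proved in \cite{GMS} for $\R^n$ and in \cite{MTZ} for smooth domains that need not be convex.

\begin{prop}[The final profile determines the solution]\label{prop:fuj}
Let $u_1,u_2$ be Type~I solutions of \eqref{eq:fuj}. If $u_1(T)=u_2(T)$ on a set of common regular points of positive measure, then $u_1\equiv u_2$. In particular, this holds for arbitrary solutions when $(n-2)p<n+2$.
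\end{prop}

\begin{proof}
The difference $v=u_1-u_2$ satisfies $|\Pc v|\le C|v|/s$. By parabolic regularity, $v$, $\nabla v$ and $v_s$ are bounded by a power of $1/s$ away from $t=0$. Let $\mathcal Z\subset\overline D$ be the set of points near which $v$ is exponentially small. By Proposition~\ref{prop:efv}(a), it contains a point $x_0\in D$.

Suppose first that $D=\R^n$. The Gaussian factor in $e^\varphi$ lets us remove the spatial cutoff, so \eqref{eq:weighted} holds with $U=\R^n$ and $E=0$. Letting $\tau\to\infty$ gives $v=0$ for $s<s_1$, where $s_1<\min(1,T)$ is arbitrary. Repeating the argument from earlier final times gives $v\equiv0$.

Now let $D$ be bounded. Suppose that $x_0\in\mathcal Z\cap D$ and that $B_{2r}(x_0)\cap\overline D$ is admissible. Apply Lemma~\ref{lem:prop}, with $\gamma(s)=r^2/(8s)$, to $v$ times a cutoff that equals one on $B_{3r/2}(x_0)$ and is supported in $B_{2r}(x_0)$. This shows that $B_r(x_0)\cap\overline D\subset\mathcal Z$. Chains of interior balls then give $D\subset\mathcal Z$.

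For $z\in\partial D$ and small $r$, take $x_0=z-\frac r2\nu(z)$. Then $(x-x_0)\cdot\nu(x)\ge r/2-Cr^2>0$ for $x\in\partial D\cap B_{2r}(x_0)$. So $B_{2r}(x_0)\cap\overline D$ is admissible, and $z\in\mathcal Z$. By compactness, $|v|\le Ce^{-c/s}$ on $\overline D$. Lemma~\ref{lem:bu} with $B=0$ completes the proof.
\end{proof}

\end{document}
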